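\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}

\newcommand{\NP}{\ensuremath{\mathsf{NP}}}
\newcommand{\PP}{\ensuremath{\mathsf{P}}}
\newcommand{\SC}{\textsc{Surjective $H$-Colouring}}
\newcommand{\Cover}{\textsc{Cover}$(M)$}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\Sol}{\mathcal{S}}
\newcommand{\move}{\mathsf{move}}
\newcommand{\reset}{\mathsf{reset}}
\newcommand{\restart}{\mathsf{restart}}
\DeclareMathOperator{\dist}{dist}

\title{The Complexity of Surjective $H$-Colouring\\ is Undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In \SC\ one must decide whether an input graph has a homomorphism onto all the vertices of a fixed graph~$H$. The complexity of this problem is known for several classes of targets, and a general classification has long been sought. We prove that no effective classification exists. From a two-counter machine $M$ we compute a reflexive graph $H$ such that \SC\ is \NP-complete if $M$ halts and is in \PP\ if $M$ does not halt. We do the same with a bipartite graph~$H$. Hence, unless $\PP=\NP$, it is undecidable whether a given target is tractable, and the tractable targets are not even recursively enumerable. This applies in particular to reflexive digraphs and to surjective constraint satisfaction problems over finite domains.
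\end{abstract}

\section{Introduction}

A \emph{homomorphism} from a graph $G$ to a graph $H$ is a map from $V(G)$ to $V(H)$ that sends edges to edges. For a fixed target $H$, deciding whether an input has such a map is the \textsc{$H$-Colouring} problem, which was classified by Hell and Ne\v{s}et\v{r}il~\cite{HN}. With finite relational structures in place of graphs one obtains the \emph{constraint satisfaction problem} (CSP). Bulatov~\cite{Bulatov} and Zhuk~\cite{Zhuk} confirmed the conjecture of Feder and Vardi~\cite{FV} that each CSP is in \PP\ or is \NP-complete. Their classification is effective: the border is marked by a polymorphism of fixed arity~\cite{Siggers}, so a finite search reveals on which side a target lies (see~\cite{ChenLarose}). The same is therefore true of \textsc{List $H$-Colouring}, where each input vertex has a list of permitted images, and of \textsc{$H$-Retraction}, where a given copy of $H$ in the input must be mapped identically.

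Our subject is \SC, in which every vertex of $H$ must occur as an image. This problem is at least as hard as \textsc{$H$-Colouring}, and it reduces to \textsc{$H$-Retraction} by a polynomial-time Turing reduction. Its classification is the main question in the area surveyed by Bodirsky, K\'ara and Martin~\cite{BKM}. Answers are known for two-element structures~\cite{CH}, for trees with loops allowed~\cite{GPS} and for graphs on at most four vertices~\cite{GJMPS}. The reflexive $4$-cycle~\cite{MP} and the irreflexive $6$-cycle~\cite{Vikas17} each needed a paper of their own. The counting version has been classified for all graphs~\cite{FGZ}.

Chen~\cite{Chen14,Chen20} gave algebraic conditions that imply hardness. Using the first of these together with a recursive gadget construction, Larose, Martin and Paulusma~\cite{LMP} classified reflexive directed cycles, reflexive tournaments and digraphs on at most three vertices. They proposed moving on to larger classes of reflexive digraphs. In all their cases the complexity agrees with that of \textsc{$H$-Retraction}. Zhuk~\cite{ZhukRainbow} then showed that this agreement fails for a $5$-ary relation on three elements, and that polymorphisms do not determine the complexity of surjective CSPs. His work leaves open whether some other criterion does, and whether polymorphisms suffice for graphs.

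\medskip
\noindent
{\bf Our Results.}
We show that there is no decidable criterion of any kind, even for reflexive graphs and even for bipartite graphs. Our main theorem needs no complexity assumption.

\begin{theorem}\label{t-main}
There is an algorithm that, given a two-counter machine $M$, constructs a connected reflexive graph and a connected bipartite graph such that, with either of them as $H$, the following holds.
\begin{enumerate}
\item If $M$ halts, then \SC\ is \NP-complete.
\item If $M$ does not halt, then \SC\ is in \PP.
\end{enumerate}
\end{theorem}

Consequently, unless $\PP=\NP$, both tractability and \NP-completeness are undecidable properties of $H$, and every effectively listed collection of sufficient conditions for tractability misses some tractable target. We also obtain \NP-complete cases that can be solved in time $2^{O(n^{1/d})}$, where $d$ is not bounded by any computable function of $|V(H)|$.

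The idea is as follows. The graph $H$ has two special vertices $\alpha$ and $\beta$. An input encodes linear equations over $\F$ and some clauses. The clauses take effect only if a particular pair of input vertices is mapped to $\alpha$ and $\beta$, so a hard input must prevent other pairs from taking these two images. We arrange that a pair can be blocked only by introducing further variables, which must then be blocked in turn. The variables are tuples of parities, and the new ones arise by a step of a counter machine in which the value of a counter is the number of terms in a parity. If $M$ halts, the counters stay bounded and polynomially many variables suffice. If $M$ does not halt, the input must contain every parity of the variables in its clauses, and then there are few enough assignments to try them all.

Several ingredients have precedents. Restarting a faulty simulation with a growing budget is the method of Dufourd, Finkel and Schnoebelen~\cite{DFS} for reset Petri nets and of Mayr~\cite{Mayr} for lossy counter machines. Zhuk's example~\cite{ZhukRainbow} exploits the fact that an input lacking certain constraints has a cheap surjective solution. Encoding tuples along paths goes back to~\cite{FV} (see also~\cite{BDJN}), and pendant paths are used to control surjective maps in~\cite{BKM,Vikas04}. For promise CSPs, Larrauri~\cite{Larrauri} proved that solvability by certain specific algorithms is undecidable; his question and his methods differ from ours.

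Section~\ref{s-pre} fixes terminology. In Section~\ref{s-families} we simulate counter machines by parities, and in Section~\ref{s-list} we turn the simulation into a list colouring problem. In Section~\ref{s-graphs} we remove the lists. Section~\ref{s-final} proves Theorem~\ref{t-main} and its consequences.

\section{Preliminaries}\label{s-pre}

Graphs are finite and undirected. A graph is \emph{reflexive} if each vertex has a loop. Bipartite graphs have no loops, and we call their two partition classes \emph{sides}. We refer to the vertices of a target as \emph{colours}. Input graphs have no loops. This loses nothing, since input loops can be deleted when the target is reflexive and force rejection when it is bipartite. Likewise, for an undirected target a directed input can be replaced by its underlying graph, so our results also cover reflexive digraphs. Homomorphisms never increase the distance between two vertices.

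All vector spaces are finite and over $\F$. Let $\Sol=s_0+S$ be an affine space, where $S$ is a vector space. The \emph{linear part} of an affine map $a$ on $\Sol$ is the linear map $s\mapsto a(s_0+s)-a(s_0)$ on $S$. If $V$ is the dual space of $S$, we regard the elements of $V^4$ as linear maps from $S$ to $\F^4$.

A \emph{two-counter machine} $M$ has counters $c_1,c_2$, a finite set $Q$ of states and an initial state $q_0$. Each state carries one instruction of one of three forms:
\begin{itemize}
\item increment $c_i$ and go to $q'$;
\item if $c_i>0$, decrement $c_i$ and go to $q'$, and otherwise go to $q''$;
\item halt.
\end{itemize}
The \emph{run} of $M$ starts in $q_0$ with both counters zero. It is undecidable whether this run halts~\cite{Minsky}. By inserting an increment and a decrement of $c_1$ before each instruction, we may assume that \emph{a run that does not halt contains infinitely many increments}.

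An instance of \textsc{Positive 1-in-3-Sat} consists of Boolean variables and a set of triples of variables, called clauses. The question is whether some assignment makes exactly one variable true in each clause. This problem is \NP-complete~\cite{Schaefer}.

From now on $M$ is fixed. Constants in running times may depend on~$M$.

\section{Counter Machines and Families of Parities}\label{s-families}

\subsection{A Simulation with Restarts}

We define a transition system with state set $Q^+=Q\cup\{\bot\}$ and four registers $0,1,2,3$. Register~$0$ holds fuel, registers $1$ and $2$ stand for the counters, and register~$3$ collects used tokens. The \emph{transitions} are the following.
\begin{itemize}
\item If $q$ increments $c_i$ and goes to $q'$, there is a transition $\move(0,i)$ from $q$ to~$q'$.
\item If $q$ tests $c_i$, with successors $q'$ and $q''$ as above, there are transitions $\move(i,3)$ from $q$ to $q'$ and $\reset(i)$ from $q$ to $q''$.
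\item For each $q\in Q$ there is a transition $\reset(0)$ from $q$ to $\bot$.
\item There are transitions $\move(1,3)$ and $\move(2,3)$ from $\bot$ to $\bot$, and a transition $\restart$ from $\bot$ to $q_0$.
\end{itemize}
A \emph{configuration} is a pair $(q,\nu)$, where $q\in Q^+$ and $\nu=(\nu_0,\ldots,\nu_3)\in\mathbb{N}^4$ gives the number of tokens in each register. The transition $\move(i,j)$ requires $\nu_i\geq1$ and moves one token from register $i$ to register $j$. The transition $\reset(i)$ sets $\nu_i$ to $0$, and $\restart$ replaces $\nu$ by $(\nu_3+1,0,0,0)$. A configuration is \emph{reachable} if it can be reached from $(q_0,(1,0,0,0))$.

\begin{lemma}\label{l-bounded}
If $M$ halts after $T$ increments, then every reachable configuration has at most $T+1$ tokens.
\end{lemma}

\begin{proof}
Only a restart can increase the number of tokens. Consider a sequence of transitions from $(q_0,(m,0,0,0))$ up to the next restart. If some $\reset(1)$ or $\reset(2)$ destroys a token, then $\nu_3\leq m-1$ just before the restart. Otherwise, until it enters $\bot$, the sequence copies an initial part of the run of $M$, with $\nu_1,\nu_2$ as the counters. Then at most $T$ tokens are moved out of register~$0$, so $\nu_3\leq T$ just before the restart. In both cases there are at most $\max\{m,T+1\}$ tokens after it, and the lemma follows by induction.
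\end{proof}

\subsection{Closed Families}

We now let the registers hold vectors. Let $V$ be a vector space, let $u=(u_0,\ldots,u_3)\in V^4$ and let $x,y\in V$. For a transition $\delta$ we define $\delta(u,x,y)\in V^4$ as follows.
\begin{itemize}
\item If $\delta$ is $\move(i,j)$, add $y$ to $u_i$ and add $x$ to $u_j$.
\item If $\delta$ is $\reset(i)$, replace $u_i$ by $0$.
\item If $\delta$ is $\restart$, take $(u_3+x,0,0,0)$.
\end{itemize}
In each case $\delta(u,x,y)$ is linear in $(u,x,y)$.

\begin{definition}
A \emph{family} over $V$ consists of a set $X\subseteq V$ containing $0$ and a set $F_q\subseteq V^4$ for each $q\in Q^+$. A pair $(u,x)\in F_q\times X$ is \emph{served} (at $q$) if every transition $\delta$ from $q$ to a state $q'$ satisfies one of the following:
\begin{itemize}
\item $\delta$ is some $\move(i,j)$ and $u_i=0$; or
\item $\delta(u,x,y)\in F_{q'}$ for some $y\in X$.
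\end{itemize}
The family is \emph{closed} if all such pairs are served, and \emph{weakly closed} if all those with $u\neq0$ and $x\neq0$ are served. A \emph{seed} is a non-zero $x\in X$ with $(x,0,0,0)\in F_{q_0}$.
\end{definition}

Let $\langle X\rangle$ be the span of $X$. The \emph{norm} $\|v\|$ of $v\in\langle X\rangle$ is the least number of elements of $X$ whose sum is $v$. It obeys the triangle inequality. If $v=a_1+\cdots+a_m$ is a shortest such sum, then any $p$ of its terms have a sum of norm exactly~$p$.

\begin{lemma}\label{l-small}
Suppose that $M$ halts. Given a basis $\xi_1,\ldots,\xi_k$ of $V$, one can construct, in time polynomial in $k$, a closed family with $X=\{0,\xi_1,\ldots,\xi_k\}$ in which every $\xi_i$ is a seed.
\end{lemma}

\begin{proof}
Here the norm is the Hamming weight. Put $u$ in $F_q$ if there is a reachable configuration $(q,\nu)$ with $\|u_i\|\leq\nu_i$ for all $i$. Every $\xi_i$ is then a seed. By Lemma~\ref{l-bounded} the reachable configurations form a fixed finite set and $|F_q|\leq(k+1)^{4(T+1)}$, so the family can be listed in polynomial time.

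Let $u\in F_q$ be bounded by $(q,\nu)$, let $x\in X$ and let $\delta$ leave $q$. If $\delta$ is $\move(i,j)$ and $u_i\neq0$, then $\nu_i\geq1$, so $\delta$ can be applied to $(q,\nu)$. Choose a basis vector $y$ that occurs in $u_i$. Then $\delta(u,x,y)$ is bounded by the resulting configuration. If $\delta$ is a reset or a restart, the same holds with $y=0$.
\end{proof}

The next lemma is the counterpart for long runs. It allows arbitrary linear dependencies in $X$, which is essential because we cannot control the inputs to our algorithm.

\begin{lemma}\label{l-large}
Consider a weakly closed family that has a seed, and let $N\geq|X|+|F_{q_0}|$.
\begin{enumerate}
\item If $M$ does not halt, then $|\langle X\rangle|\leq N$.
\item If the run of $M$ contains at least $d\geq1$ increments, then $\dim\langle X\rangle\leq dN^{1/d}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first prove the following.

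\smallskip
\noindent{\bf Claim.} \emph{Suppose that the run of $M$ contains at least $m\geq1$ increments and that $(v,0,0,0)\in F_{q_0}$ for some $v$ of norm $m$. Then $(v',0,0,0)\in F_{q_0}$ for every $v'$ of norm $m+1$.}

\smallskip
\noindent\emph{Proof of the Claim.} Take shortest sums $v=a_1+\cdots+a_m$ and $v'=b_1+\cdots+b_{m+1}$. All their terms are non-zero. Consider the following sequence of transitions from $(q_0,(m,0,0,0))$. Copy the run of $M$ up to and including its $m$th increment, go to $\bot$, and move all tokens from registers $1$ and $2$ to register~$3$. Every reset in this sequence is applied to an empty register. Hence there are $m$ tokens throughout, and the sequence ends in $(\bot,(0,0,0,m))$.

We follow this sequence in the family, starting from $u=(v,0,0,0)$. We use $x=a_l$ for the $l$th move out of register~$0$, we use $x=b_l$ for the $l$th move into register~$3$, and we use $x=a_1$ for resets. When the configuration is $(q,\nu)$, the current tuple $u$ will satisfy
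\begin{equation}\label{e-inv}
u\in F_q,\qquad u_3=b_1+\cdots+b_{\nu_3},\qquad \|u_i\|\geq\nu_i\quad(0\leq i\leq3).
\end{equation}
Suppose that \eqref{e-inv} holds and that the next transition is $\delta$, leading to $q'$. As $m\geq1$, we have $u\neq0$, so $(u,x)$ is served. If $\delta$ is $\move(i,j)$, then $\nu_i\geq1$ and so $u_i\neq0$. Thus in every case $\delta(u,x,y)\in F_{q'}$ for some $y\in X$, and we take this as the new tuple.

We check \eqref{e-inv} for the new tuple. The statements about register~$3$ are immediate. Until register~$0$ is reset, $u_0$ is the sum of $v$ and $m-\nu_0$ elements of $X$, so $\|u_0\|\geq\nu_0$; afterwards $\nu_0=0$. Let $i\in\{1,2\}$. Suppose that there have been $p$ moves into register $i$ and $p'$ moves out of it since its last reset, or since the start if it has not been reset. Then $\nu_i=p-p'$, and $u_i$ is the sum of $p$ different terms $a_l$ and $p'$ further elements of $X$. Hence $\|u_i\|\geq p-p'$.

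At the end we have a non-zero $u\in F_\bot$ with $u_3=b_1+\cdots+b_m$. The pair $(u,b_{m+1})$ is served, and the restart gives $(v',0,0,0)\in F_{q_0}$. This proves the Claim.

\smallskip
Suppose that the run contains at least $d$ increments. A seed has norm $1$, and the norms that occur in $\langle X\rangle$ form an interval of integers. By the Claim and induction, $(v,0,0,0)\in F_{q_0}$ whenever $2\leq\|v\|\leq d$. The vectors of norm at most $1$ lie in $X$, so at most $N$ vectors have norm at most $d$.

If $M$ does not halt, this holds for all $d$, which gives~(1). For (2), let $k=\dim\langle X\rangle$. We may assume $k\geq d$. As $X$ contains a basis of $\langle X\rangle$, we obtain $(k/d)^d\leq\binom{k}{d}\leq N$.
\end{proof}

\section{A List Problem with Two Special Colours}\label{s-list}

\subsection{The Target Graph}

The \emph{sorts} are the states $q\in Q^+$ and one further symbol $*$. Their value spaces are $W_q=\F^4$ and $W_*=\F$. For a family we also write $F_*$ for $X$.

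A \emph{type} $R$ of arity $r\geq2$ consists of sorts $\sigma_1,\ldots,\sigma_r$, a non-empty affine subspace $A_R$ of $W_{\sigma_1}\times\cdots\times W_{\sigma_r}$, and a set $B_R\subseteq A_R$ of \emph{good} tuples. For $w\in W_\sigma$, the \emph{bracket} $[w]$ is the sequence of all translates $w+c$, for $c\in W_\sigma$ in a fixed order. It occupies $|W_\sigma|$ consecutive positions, each of sort $\sigma$. We use the following finite set of types.

\medskip
\noindent{\bf Step types.} Let $q\in Q^+$, let $D$ be a set of move transitions leaving $q$, and let $c\in\F^4$ and $c'\in\F$. Let $\delta_1,\ldots,\delta_p$ be the transitions leaving $q$ that are not in $D$. The corresponding type has the tuples
\[
\bigl(u+c,\ [y_1],\ [\delta_1(u,x,y_1)],\ \ldots,\ [y_p],\ [\delta_p(u,x,y_p)],\ x+c'\bigr),
\]
where $x,y_1,\ldots,y_p\in\F$, and $u\in\F^4$ satisfies $u_i=0$ for each $\move(i,j)\in D$. The first position has sort $q$. The last position and the brackets $[y_l]$ have sort $*$. The sort of $[\delta_l(u,x,y_l)]$ is the state to which $\delta_l$ leads. No tuple is good.

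\medskip
\noindent{\bf Idle types.} For every ordered pair of sorts $(\sigma,\sigma')$ that is not of the form $(q,*)$ with $q\in Q^+$, there is a binary type with $A_R=W_\sigma\times W_{\sigma'}$. No tuple is good.

\medskip
\noindent{\bf The clause type.} Its tuples are
\[
\bigl(0,\ [x_1],[x_2],[x_3],\ [(x_1,0,0,0)],[(x_2,0,0,0)],[(x_3,0,0,0)],\ 0\bigr)
\]
for $x_1,x_2,x_3\in\F$. The last three brackets have sort $q_0$, and all other positions have sort $*$. A tuple is good if exactly one of $x_1,x_2,x_3$ equals $1$.

\medskip
We define a graph $K$ with two classes of colours.

The \emph{variable colours} are $o$, $\alpha$, $\beta$ and the pairs $(\sigma,a)$, where $\sigma$ is a sort and $a\in W_\sigma\setminus\{0\}$. Put $\Lambda_0=\{o,\alpha,\beta\}$ and $\Lambda_\sigma=\Lambda_0\cup\{(\sigma,a):a\neq0\}$. The colour $(\sigma,a)$ \emph{encodes} $a$, and each colour in $\Lambda_0$ encodes $0$.

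The \emph{link colours} are the quadruples $(R,j,\tau,\varphi)$, where $R$ is a type of arity $r$, $1\leq j\leq2r-1$ and $\tau\in A_R$. The \emph{flag} $\varphi$ lies in $\{0,1\}$ if $j$ is even and in $\{0,1,2\}$ if $j$ is odd. Let $\Lambda_{R,j}$ be the set of link colours with given $R$ and~$j$.

The edges of $K$ are as follows.
\begin{itemize}
\item[(E1)] $(R,j,\tau,\varphi)$ is adjacent to $(R,j+1,\tau,\varphi')$, unless $(\varphi,\varphi')=(1,0)$.
\item[(E2)] For $\varphi\neq2$, the colour $(R,2i-1,\tau,\varphi)$ is adjacent to each $c\in\Lambda_{\sigma_i}$ that encodes the $i$th entry $\tau[i]$, with two exceptions:
\begin{itemize}
\item $i=1$, $\varphi=0$ and $c=\alpha$;
\item $i=r$, $\varphi=1$, $c=\beta$ and $\tau\notin B_R$.
\end{itemize}
\end{itemize}
Thus $\alpha$ at the first position of a constraint raises flag $1$. This flag travels to the last position, where it forbids $\beta$ unless the tuple is good. A position with no variable attached can interrupt the signal by using flag $2$.

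The graph $K$ is bipartite, one side being the link colours with odd $j$. Its \emph{blocks} are the sets $\Lambda_{R,j}$ and the set of all variable colours. Let $\mathcal{L}$ consist of $\Lambda_0$, the sets $\Lambda_\sigma$ and $\Lambda_{R,j}$, and the singletons $\{c\}$ with $c\in V(K)\setminus\{\alpha,\beta\}$. Every member of $\mathcal{L}$ lies within one block and contains a colour other than $\alpha$ and $\beta$. Non-empty intersections of members of $\mathcal{L}$ belong to~$\mathcal{L}$.

\begin{definition}
An instance of \Cover\ is a graph $G$ with a list $L(v)\in\mathcal{L}$ for each vertex $v$. A \emph{solution} is a homomorphism $h$ from $G$ to $K$ with $h(v)\in L(v)$ for all $v$ whose image contains both $\alpha$ and $\beta$. The question is whether a solution exists.
\end{definition}

\subsection{Hardness when the Machine Halts}

\begin{lemma}\label{l-hard}
If $M$ halts, then \Cover\ is \NP-hard.
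\end{lemma}

\begin{proof}
Take an instance of \textsc{Positive 1-in-3-Sat} with variables $\xi_1,\ldots,\xi_k$. We view these as the coordinate functions on $\F^k$ and take the closed family of Lemma~\ref{l-small} over their span. For each sort $\sigma$, each $f\in F_\sigma$ and each $c\in W_\sigma$, create a \emph{standard} vertex with list $\Lambda_\sigma$. It has sort $\sigma$ and is labelled by the affine map $f+c$ from $\F^k$ to $W_\sigma$. Create two more vertices $t,t'$ of sort $*$, with list $\Lambda_*$ and label $0$. We call all these vertices \emph{variable vertices}.

A \emph{gadget} of type $R$ on variable vertices $p_1,\ldots,p_r$ is a new path $v_1,\ldots,v_{2r-1}$, with $L(v_j)=\Lambda_{R,j}$, together with the edges $v_{2i-1}p_i$. We say that it goes \emph{from} $p_1$ \emph{to} $p_r$. In each gadget that we add, $p_i$ has sort $\sigma_i$, and the labels of $p_1,\ldots,p_r$ evaluate to a tuple of $A_R$ at every point of $\F^k$. Brackets are always filled with standard vertices.

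For each clause, add a gadget of the clause type from $t$ to $t'$ whose $x_1,x_2,x_3$ are the variables of the clause. The necessary vertices exist because each $\xi_i$ is a seed.

For each ordered pair $(p,p')\neq(t,t')$ of distinct variable vertices, add a gadget from $p$ to $p'$ as follows. If their sorts are not of the form $(q,*)$, use the idle type. Otherwise their labels are $u+c$ and $x+c'$, with $u\in F_q$ and $x\in X$. Let $D$ be the set of transitions $\move(i,j)$ leaving $q$ with $u_i=0$. Since $(u,x)$ is served, for each remaining transition $\delta_l$ there is $y_l\in X$ such that $\delta_l(u,x,y_l)$ belongs to the family at the appropriate state. These give the vertices for a gadget of the step type with parameters $q,D,c,c'$. The whole construction takes polynomial time.

Suppose that $s\in\F^k$ satisfies the formula. Colour $t$ by $\alpha$ and $t'$ by $\beta$. Give each standard vertex the colour in its list that encodes the value of its label at $s$, using $o$ for $0$. On each gadget use the tuple of these values, with flag $1$ throughout if the gadget goes from $t$, and flag $0$ throughout otherwise. The only gadgets from $t$ to $t'$ are the clause gadgets, and their tuples are good. So this is a solution.

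Conversely, let $h$ be a solution, with $h(p)=\alpha$ and $h(p')=\beta$. Then $p$ and $p'$ are distinct variable vertices. Consider any gadget from $p$ to $p'$. By (E2), it does not use flag $2$ and its first vertex has flag $1$. By (E1), all its vertices have flag $1$ and the same tuple. By (E2) again, this tuple is good. Step types and idle types have no good tuples, so $(p,p')=(t,t')$, and every clause gadget has a good tuple. The values encoded by $h$ on the standard vertices of sort $*$ labelled $\xi_1,\ldots,\xi_k$ therefore satisfy the formula.
\end{proof}

\subsection{An Algorithm when the Machine Runs for Long}

Let $(G,L)$ be an arbitrary instance of \Cover\ with $n$ vertices. A vertex is a \emph{variable vertex} if its list consists of variable colours. Otherwise its list lies in some $\Lambda_{R,j}$, and it is a \emph{link vertex} of \emph{kind} $(R,j)$, which is \emph{odd} if $j$ is odd. A vertex is \emph{pinned} if its list is a singleton. We reject the instance unless every edge joins link vertices of kinds $(R,j)$ and $(R,j+1)$, or joins an odd link vertex to a variable vertex.

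We first separate out the linear equations. A variable vertex with list $\Lambda_\sigma$ or $\{(\sigma,a)\}$ is given sort $\sigma$. One with list $\Lambda_0$ or $\{o\}$ is given sort $*$. Introduce an unknown $a_p\in W_\sigma$ for each variable vertex $p$ of sort $\sigma$, and an unknown $\tau_v\in A_R$ for each link vertex $v$ of kind $(R,j)$. Impose these equations:
\begin{itemize}
\item a pinned vertex has the value or tuple given by its colour, and $a_p=0$ if $L(p)=\Lambda_0$;
\item $\tau_v=\tau_{v'}$ for adjacent link vertices $v,v'$;
\item if $v$ has kind $(R,2i-1)$ and is adjacent to a variable vertex $p$, then $a_p=\tau_v[i]$ if $p$ has sort $\sigma_i$, and $a_p=0$ and $\tau_v[i]=0$ if it does not.
\end{itemize}
Let $\Sol$ be the affine space of solutions of these equations. We regard $a_p$ and $\tau_v$ as affine maps on $\Sol$. Every solution of the instance yields a point of $\Sol$, because $\Lambda_\sigma\cap\Lambda_{\sigma'}=\Lambda_0$ for distinct sorts. We reject if $\Sol$ is empty.

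Next we consider the flags. We reject if a vertex pinned with flag $2$ has a variable neighbour. A link vertex is \emph{detached} if it is pinned with flag $2$, or if it is odd and unpinned and has no variable neighbour. No other link vertex can receive flag $2$. A \emph{trail} is a path of non-detached link vertices of kinds $(R,j),(R,j+1),\ldots,(R,j')$, in this order, where $j\leq j'$. By (E1), if the first vertex of a trail receives flag $1$, then so do all its vertices. We therefore reject if some trail leads from a vertex pinned with flag $1$ to a vertex pinned with flag $0$.

All these tests take polynomial time, and we now assume that the instance has passed them. The equations give the following observation.
\begin{itemize}
\item[$(\dagger)$] If a trail contains a pinned vertex, then $\tau_v$ is constant on $\Sol$ for each of its vertices $v$, and $a_p$ is constant on $\Sol$ for each variable vertex $p$ adjacent to it.
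\end{itemize}
For a variable vertex $t$, let $Z(t)$ be the set of last vertices of those trails whose first vertex is either pinned with flag $1$, or is of a kind $(R,1)$ and adjacent to $t$. This set can be found by a graph search.

\begin{lemma}\label{l-criterion}
The instance has a solution if and only if there are distinct unpinned variable vertices $t,t'$ and a point $s\in\Sol$ such that
\begin{itemize}
\item[\rm(C1)] $a_t(s)=0$ and $a_{t'}(s)=0$;
\item[\rm(C2)] no vertex of $Z(t)$ is pinned with flag $0$; and
\item[\rm(C3)] if $v\in Z(t)$ is adjacent to $t'$ and has kind $(R,2r-1)$, where $r$ is the arity of $R$, then $\tau_v(s)\in B_R$.
\end{itemize}
\end{lemma}

\begin{proof}
(Forwards.) Given a solution, choose $t$ coloured $\alpha$ and $t'$ coloured $\beta$, and let $s$ be the point that it yields. Then $t,t'$ are unpinned and (C1) holds. By (E1) and (E2), every vertex of $Z(t)$ has flag $1$. This gives (C2) and (C3).

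(Backwards.) Colour $t$ by $\alpha$ and $t'$ by $\beta$. Give each other variable vertex $p$ the colour in its list that encodes $a_p(s)$, using $o$ for $0$. Give each link vertex $v$ the tuple $\tau_v(s)$. Its flag is $2$ if it is detached, $1$ if it lies in $Z(t)$, and $0$ otherwise. The equations and (C2) show that all lists are respected.

If a vertex of kind $(R,j)$ lies in $Z(t)$, then each of its neighbours of kind $(R,j+1)$ is detached or lies in $Z(t)$. So edges between link vertices are preserved. A link vertex with a variable neighbour is not detached. The first exception in (E2) does not arise, by the definition of $Z(t)$, and the second does not arise, by (C3). So the remaining edges are preserved too.
\end{proof}

\begin{lemma}\label{l-easy}
If $M$ does not halt, then \Cover\ is in \PP. If the run of $M$ contains at least $d\geq1$ increments, then \Cover\ can be solved in time $2^{O(n^{1/d})}$.
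\end{lemma}

\begin{proof}
Put $\Theta=n+2$ for the first statement and $\Theta=2^{\lceil d(n+2)^{1/d}\rceil}$ for the second. We give an algorithm whose running time is polynomial in $n$ and~$\Theta$.

A trail is \emph{full} if it has no pinned vertex and runs from kind $(R,1)$ to kind $(R,2r-1)$, where $r$ is the arity of $R$. Let $C$ be the set of last vertices of full trails of the clause type. Define an affine map on $\Sol$ by $\pi(s)=(\tau_v(s))_{v\in C}$. Gaussian elimination gives a description of $\pi(\Sol)$, and in particular its size.

Suppose first that $|\pi(\Sol)|\leq\Theta$. Condition (C2) does not depend on $s$. Condition (C3) depends only on $\pi(s)$, for the following reason. If the type of a vertex $v$ in (C3) is not the clause type, then it has no good tuples. If it is the clause type, then either $v\in C$, or $\tau_v$ is constant by $(\dagger)$. We can therefore try all $t,t'$ and all points of $\pi(\Sol)$, testing (C1) by linear algebra. By Lemma~\ref{l-criterion} this decides the instance.

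If $|\pi(\Sol)|>\Theta$, the algorithm accepts. The rest of the proof shows that this is correct.

Fix $s_0\in\Sol$, write $\Sol=s_0+S$, and let $V$ be the dual of $S$. Call a variable vertex $p$ \emph{centred} if $a_p(s_0)=0$. For each sort $\sigma$, let $F_\sigma$ consist of $0$ and the linear parts of the maps $a_p$ for centred $p$ of sort $\sigma$. With $X=F_*$ this is a family over $V$, and $|X|+|F_{q_0}|\leq n+2$.

\smallskip
\noindent{\bf Claim.} \emph{Let $[w]$ be a bracket of sort $\sigma$ in the tuple of a full trail, so that $w$ is an affine map on $\Sol$. Then the linear part of $w$ lies in $F_\sigma$.}

\smallskip
\noindent\emph{Proof of the Claim.} One entry of the bracket is $w+w(s_0)$. It vanishes at $s_0$ and has the same linear part as $w$. The odd vertex of the trail that corresponds to this entry is neither pinned nor detached, so it has a variable neighbour $p$. If $p$ has sort $\sigma$, then $a_p=w+w(s_0)$ and $p$ is centred. Otherwise the entry is identically zero, and so is its linear part. This proves the Claim.

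\smallskip
For $v\in C$, the tuple $\tau_v$ is determined by its three coordinates $x_1,x_2,x_3$. By the Claim their linear parts lie in $X$. Hence $|\langle X\rangle|\geq|\pi(\Sol)|>\Theta$. Since $\pi$ is not constant, one of these linear parts is non-zero. By the Claim, applied to the corresponding bracket of sort $q_0$, it is a seed. Lemma~\ref{l-large} now shows that the family is not weakly closed.

So there are $q\in Q^+$ and non-zero $u\in F_q$ and $x\in X$ such that $(u,x)$ is not served. Choose centred vertices $t$ of sort $q$ and $t'$ of sort $*$ for which $a_t$ and $a_{t'}$ have linear parts $u$ and $x$. These vertices are distinct. They are unpinned, since $a_t$ and $a_{t'}$ are not constant. We verify the conditions of Lemma~\ref{l-criterion} for $t,t',s_0$.

Condition (C1) holds because $t$ and $t'$ are centred. A trail that violates (C2) cannot start at a vertex pinned with flag $1$, by our initial tests. It cannot start at a neighbour of $t$ either, by $(\dagger)$. So (C2) holds.

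Finally, suppose that some $v\in Z(t)$ of kind $(R,2r-1)$ is adjacent to $t'$. Take a trail that witnesses $v\in Z(t)$. As $a_{t'}$ is not constant, $(\dagger)$ shows that it has no pinned vertex. So it is full, and its first vertex is adjacent to $t$. As neither $a_t$ nor $a_{t'}$ is constant, the equations force the first and last sorts of $R$ to be $q$ and $*$. Thus $R$ is a step type for $q$, with some set $D$ of moves.

Take linear parts in the tuple of this trail. The first entry gives $u$ and the last gives $x$, and $u_i=0$ for every $\move(i,j)\in D$. For each other transition $\delta_l$, leading to a state $q'$, let $y$ be the linear part of $y_l$. The Claim gives $y\in X$ and, since $\delta_l$ is linear, $\delta_l(u,x,y)\in F_{q'}$. So $(u,x)$ is served, a contradiction. Hence no such $v$ exists, and (C3) holds vacuously.
\end{proof}

\section{From Lists to Surjective Colourings}\label{s-graphs}

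\subsection{The Two Graphs}

We treat the reflexive and bipartite cases together. In the bipartite case, let $K'=K$. In the reflexive case, obtain $K'$ from $K$ by turning every block into a reflexive clique. Using $K'$ in place of $K$ does not make \Cover\ harder. Indeed, in the reflexive case an edge between two vertices with lists in the same block is always preserved and can be deleted. Once no such edge remains, the solutions for $K'$ and for $K$ are the same.

We extend $K'$ to a graph $J$ by adding \emph{hubs}. In the reflexive case there is one hub $z$, adjacent to all of $V(J)$. In the bipartite case there is a hub $z$ on the side of the variable colours and a hub $\bar z$ on the other side. Each of them is adjacent to all vertices of $J$ on the side opposite to it.

Write $\mathcal{L}=\{L_1,\ldots,L_m\}$ and put $L_{m+1}=L_{m+2}=\{z\}$. All colours in $L_i$ have the same distance $\varepsilon_i\in\{0,1,2\}$ from $z$. Let
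\[
\ell_i=i+2-\varepsilon_i\quad(1\leq i\leq m),\qquad \ell_{m+1}=\ell_{m+2}=m+3.
\]
For each $i$, add a new path $P_i$ with vertices $e_{i,1},\ldots,e_{i,\ell_i}$, and join $e_{i,1}$ to every colour in $L_i$. We call $P_i$ a \emph{tail} and $e_{i,\ell_i}$ its \emph{tip}. In the reflexive case, give every tail vertex a loop. The resulting graph is $H$. It is connected, it is reflexive or bipartite as required, and it can be computed from $M$.

The \emph{depth} of a colour is its distance from $z$. Colours in $J$ have depth at most $2$. The tip of $P_i$ has depth $i+2$ for $i\leq m$, and the tips of the two \emph{long} tails $P_{m+1},P_{m+2}$ have depth $m+3$.

\subsection{Enforcing the Lists}

\begin{lemma}\label{l-forward}
There is a polynomial-time many-one reduction from \Cover\ to \SC.
\end{lemma}

\begin{proof}
Let $(G,L)$ be an instance. We may assume that each edge joins vertices whose lists lie on opposite sides of $K$, as otherwise there is no solution. For every $c\in V(K)\setminus\{\alpha,\beta\}$, add to $G$ an isolated vertex with list $\{c\}$. This does not change the answer.

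Form $G'$ from $G$ by adding a copy of the subgraph of $H$ induced by the hubs and tails, without its loops. We mark the copies with primes. Join $v\in V(G)$ to the copy of the hub that is adjacent to the colours in $L(v)$, and join $v$ to $e'_{i,1}$ whenever $L(v)\subseteq L_i$. Define depth in $G'$ as distance from $z'$. A vertex of $G$ with list $L_i$ has depth $\varepsilon_i$. Each copy of a tail vertex has the same depth as its original, since the added isolated vertices ensure that every tail is attached.

A solution of $(G,L)$ extends to a surjective homomorphism from $G'$ to $H$ by sending each copy to its original.

Conversely, let $h$ be a surjective homomorphism from $G'$ to $H$. The tips of the long tails of $H$ are at distance $2(m+3)$. Their preimages are at least as far apart, so they are the tips of the long tails of $G'$. The path between these tips is then mapped bijectively onto the corresponding path of $H$. After exchanging the two long tails of $H$ if necessary, $h$ maps $z'$ and the long tails identically. In particular, $h$ does not increase depth.

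We show for $i=m,m-1,\ldots,1$ that $h$ maps $P'_i$ identically. A preimage of the tip of $P_i$ has depth at least $i+2$. It does not lie on a tail $P'_j$ with $j>i$, as these are mapped identically. So it is the tip of $P'_i$. A shortest path from $z'$ to this tip is mapped to a shortest path from $z$ to the tip of $P_i$, and the assertion follows.

If $v\in V(G)$ has list $L_i$, then $h(v)$ is adjacent to $e_{i,1}$ and has depth at most $\varepsilon_i$. Hence $h(v)\in L_i$. The tails and $z'$ are not mapped to $\alpha$ or $\beta$. In the bipartite case neither is $\bar z'$, whose image is adjacent to $z$. So $\alpha$ and $\beta$ are used on $G$. As no edge of $G$ has both its lists in one block, the restriction of $h$ to $G$ is a solution.
\end{proof}

\subsection{Recovering the Lists}

Now let $G$ be any input to \SC. A \emph{witness system} is a choice of distinct vertices $w_c\in V(G)$, one for each $c\in V(H)$. Given a witness system, define
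\[
\mu_i(v)=\max_{1\leq j\leq\ell_i}\bigl(j-\dist_G(v,w_{e_{i,j}})\bigr)\qquad(1\leq i\leq m+2),
\]
where the value $-\infty$ is allowed. A vertex $v$ is \emph{high} if $\mu_i(v)\geq1$ for some $i$. It is \emph{anchored} if it is not high, and either $\mu_i(v)=0$ for some $i$ or $v=w_c$ for some $c\in V(J)$. All other vertices are \emph{free}.

A homomorphism $h$ from $G$ to $H$ is \emph{normal} if
\begin{itemize}
\item $h(w_c)=c$ for all $c\in V(H)$;
\item $h(v)=e_{i,\mu_i(v)}$ whenever $\mu_i(v)\geq1$;
\item $h(v)\in L_i$ whenever $\mu_i(v)=0$; and
\item every free vertex is mapped to a hub.
\end{itemize}

\begin{lemma}\label{l-normal}
If some homomorphism $h$ from $G$ to $H$ satisfies $h(w_c)=c$ for all $c$, then there is a normal homomorphism.
\end{lemma}

\begin{proof}
Suppose that $\mu=\mu_i(v)\geq0$, with the maximum attained at $j$. There is a walk of length $j-\mu$ in $H$ from $e_{i,j}$ to $h(v)$. This has three consequences.
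\begin{itemize}
\item[(a)] Either $h(v)=e_{i,l}$ with $l\geq\mu$, or $\mu=0$ and $h(v)\in L_i$.
\item[(b)] In the bipartite case, $h(v)$ is on the side of $e_{i,\mu}$ if $\mu\geq1$, and on the side of $L_i$ if $\mu=0$.
\item[(c)] The colour $h(v)$ lies on no tail other than $P_i$.
\end{itemize}
Fix a colour $c_i\in L_i$ for each $i$, and define $h'$ as follows.
\begin{itemize}
\item If $\mu_i(v)\geq1$, put $h'(v)=e_{i,\mu_i(v)}$. By (a) and (c), $\mu_{i'}(v)<0$ for all $i'\neq i$.
\item If $v$ is anchored and $h(v)\in V(J)$, put $h'(v)=h(v)$.
\item If $v$ is anchored and $h(v)$ lies on $P_i$, put $h'(v)=c_i$. Here $v$ is not the witness of a colour in $J$. So, by (c), $\mu_i(v)=0$ and $\mu_{i'}(v)<0$ for all $i'\neq i$.
\item If $v$ is free, let $h'(v)$ be a hub, chosen on the side of $h(v)$ in the bipartite case.
\end{itemize}
By (a), we have $\mu_i(w_{e_{i,j}})=j$, and the witnesses of colours in $J$ are not high. It follows that $h'$ meets the four conditions for being normal. In the bipartite case, (b) shows that $h'(v)$ is always on the side of $h(v)$.

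It remains to check an edge $vv'$. Suppose that $\mu_i(v)\geq1$. Then $\mu_i(v')\geq0$, and the two values differ by at most $1$. In the bipartite case they differ by exactly $1$, by (b). Hence $h'(v)$ and $h'(v')$ are adjacent.

So suppose that neither end is high. Then both new colours lie in $J$. If one end is free, its new colour is a hub, which is adjacent to the other new colour. If both ends keep their colours, there is nothing to prove. Otherwise both are anchored and, say, $h(v)$ lies on $P_i$. Then $h(v')$ lies on $P_i$ or in $L_i$, so both new colours lie in $L_i$. In the reflexive case $L_i$ is a reflexive clique. In the bipartite case this situation cannot occur, because $L_i$ lies on one side and $h'$ keeps sides.
\end{proof}

\begin{lemma}\label{l-backward}
On inputs with $n$ vertices, \SC\ can be solved in polynomial time using polynomially many calls to \Cover\ on instances with at most $n$ vertices.
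\end{lemma}

\begin{proof}
There are at most $n^{|V(H)|}$ witness systems. For each of them we assign lists to the vertices of $G$.
\begin{itemize}
\item A high vertex $v$ gets the list $\{e_{i,\mu_i(v)}\}$, where $\mu_i(v)\geq1$. We discard the system if this $i$ is not unique.
\item A free vertex gets a list consisting of one hub. In the bipartite case we choose the hubs according to a proper $2$-colouring of $G$ that puts each $w_c$ on the side of $c$. We discard the system if there is no such $2$-colouring.
\item An anchored vertex $v$ gets the intersection of the following sets: each $L_i$ with $\mu_i(v)=0$; the set $\{c\}$ if $v=w_c$ and $c\notin\{\alpha,\beta\}$; and $\Lambda_0$ if $v\in\{w_\alpha,w_\beta\}$.
\end{itemize}
We discard the system if some list is empty or if $c\notin L(w_c)$ for some $c$. Let $U$ be the set of vertices whose lists lie in $V(K)$. These lists belong to $\mathcal{L}$, and each vertex outside $U$ has a single permitted colour. We also discard the system unless, for every edge $vv'$ with $v\notin U$, the colour of $v$ is adjacent to every colour in $L(v')$. We accept if, for some remaining system, $(G[U],L)$ has a solution with target $K'$. As noted above, this takes one call to \Cover.

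Suppose that we accept. The solution on $U$ and the colours outside $U$ together form a homomorphism from $G$ to $H$. It uses $\alpha$ and $\beta$, and it maps $w_c$ to $c$ for every other colour $c$. So it is surjective.

Conversely, suppose that $G$ has a surjective homomorphism to $H$. By Lemma~\ref{l-normal}, some witness system has a normal homomorphism $h$. In the bipartite case we may assume that $h$ agrees with the chosen $2$-colouring. Indeed, that colouring is unique on components containing a witness, and all vertices of the other components are free. Then $h(v)\in L(v)$ for all $v$, and the system passes the tests on lists.

Consider an edge $vv'$ with $v\notin U$. If $v'\notin U$, the edge test holds because $h$ is a homomorphism. Let $v'\in U$. If $h(v)$ is a hub, then it is adjacent to $h(v')$ and hence to the whole block containing $L(v')$. Otherwise $v$ is high, and as $v'$ is not high, we have $\mu_i(v)=1$ and $\mu_i(v')=0$ for some $i$. Then $h(v)=e_{i,1}$ and $L(v')\subseteq L_i$. So the system is not discarded. Finally $w_\alpha,w_\beta\in U$, so the restriction of $h$ to $U$ is a solution, and we accept.
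\end{proof}

\section{Final Steps for Undecidability}\label{s-final}

\begin{proof}[Proof of Theorem~\ref{t-main}]
Take either of the graphs $H$ of Section~\ref{s-graphs}. Its construction uses only the instructions of $M$, and \SC\ is in \NP. If $M$ halts, the problem is \NP-hard by Lemmas~\ref{l-hard} and~\ref{l-forward}. If $M$ does not halt, it is in \PP\ by Lemmas~\ref{l-easy} and~\ref{l-backward}.
\end{proof}

In the next two corollaries, $\mathcal{C}$ is either the class of connected reflexive graphs or the class of connected bipartite graphs, and $H_M\in\mathcal{C}$ is the graph constructed from $M$. We call $H$ \emph{tractable} if \SC\ is in \PP, and \emph{hard} if it is \NP-complete.

\begin{corollary}\label{c-undecidable}
Assume that $\PP\neq\NP$. No recursively enumerable subset of $\mathcal{C}$ contains all the tractable graphs in $\mathcal{C}$ and none of the hard ones. In particular, it is undecidable whether a given $H\in\mathcal{C}$ is tractable, and it is undecidable whether it is hard.
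\end{corollary}

\begin{proof}
Such a subset would contain $H_M$ exactly when $M$ does not halt. The non-halting machines would then be recursively enumerable, which they are not. For the last sentence, apply this to the set of tractable graphs and to the set of graphs that are not hard.
\end{proof}

Thus, if $\PP\neq\NP$, every sound and recursively axiomatised theory fails to prove the tractability of some tractable graph in $\mathcal{C}$. Moreover, since the targets with a tractable retraction problem form a decidable set, infinitely many tractable graphs in $\mathcal{C}$ have an \NP-complete retraction problem.

The hard cases can also be far easier than one might expect.

\begin{corollary}\label{c-time}
Let $f$ be a computable function on the positive integers. There is a hard graph $H\in\mathcal{C}$ for which \SC\ can be solved in time $2^{O(n^{1/d})}$, where $d=f(|V(H)|)$.
\end{corollary}

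\begin{proof}
Some halting machine $M$ performs at least $f(|V(H_M)|)$ increments. Otherwise we could decide whether any given $M$ halts by running it until it halts or performs that many increments. The graph $H_M$ is hard by Theorem~\ref{t-main}, and the time bound follows from Lemmas~\ref{l-easy} and~\ref{l-backward}.
\end{proof}

If \textsc{3-Sat} with $k$ variables cannot be solved in time $2^{o(k)}$, then no polynomial-time many-one reduction from \textsc{3-Sat} to the problem in Corollary~\ref{c-time} produces graphs with $o(k^d)$ vertices. Under this hypothesis, any method that proves all the hard cases must use reductions whose exponent has no computable bound in terms of the target.

\section{Conclusion}

We have shown that, unless $\PP=\NP$, the classifications known for particular classes of targets cannot be extended to an effective classification of all reflexive graphs or all bipartite graphs. The same then holds for reflexive digraphs and for surjective CSPs in general. We close with three questions.

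First, our targets grow with the machine. For surjective CSPs on a two-element domain the classification is decidable~\cite{CH}. Does it become undecidable on some fixed finite domain, when relations of arbitrary arity are allowed?

Second, which natural classes of targets still admit an effective classification? Reflexive semicomplete digraphs, which include the tournaments of~\cite{LMP}, are one candidate.

Third, \textsc{$H$-Compaction} requires every non-loop edge of $H$ to be covered as well. Our algorithm moves $\alpha$ and $\beta$ to new vertices of the input, and this may uncover edges incident with them. We do not know whether the complexity of \textsc{$H$-Compaction} is decidable.

\end{document}
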